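\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sh}{\mathbin{\sqcup\!\sqcup}}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\QLi}{QLi}
\DeclareMathOperator{\CoLie}{CoLie}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\crr}{cr}

\title{On the functional equations for polylogarithms of even weight.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
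Rudenko described the one-variable functional equations of the weight four polylogarithm by an exact sequence ending in the Bloch group. We extend this sequence to every even weight $2k$ and to every field of characteristic zero.

Our main result says that a combination of multiple polylogarithms of weight $2k$ has vanishing $(k-1)$-fold truncated cobracket if and only if it is a sum of polylogarithms of depth less than $k$ and of values of one further function of $k-1$ variables, $\Li_{k;1,\dots,1}(1,x_2,\dots,x_k)$. This reduces Goncharov's depth conjecture in weight $2k$ and depth $k$, for all $k$, to the depth reduction of that one function.
\end{abstract}

\section{Introduction.}

Throughout, $F$ is a field of characteristic zero, $k\ge 2$, and vector spaces are over $\Q$.

Functional equations modulo products are conveniently recorded in the graded Lie coalgebra $(\cL(F),\Delta)$ of multiple polylogarithms, constructed in \cite{MR} and \cite{CMRR}. Its component $\cL_n(F)$ of weight $n$ is spanned by correlators $\Cor(a_0,\dots,a_n)$ with $a_i\in F$. They are cyclically symmetric and, for $n\geq2$, invariant under affine maps. The defining relations say that an element of $\cL_n(F(t))$, $n\ge2$, with zero cobracket does not depend on $t$. For $F=\C$ the Hodge realization turns identities in $\cL(F)$ into identities between single-valued polylogarithms. Iterated integrals are given by
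$$I(a_0;a_1,\dots,a_n;a_{n+1})=\Cor(a_1,\dots,a_{n+1})-\Cor(a_0,\dots,a_n).$$
We write $0^m$ for a string of $m$ zeros.

\begin{definition}
For $x_1,\dots,x_d\in F^\times$ the multiple polylogarithm of weight $n_0+\dots+n_d$ and depth $d$ is
$$\Li_{n_0;n_1,\dots,n_d}(x_1,\dots,x_d)=(-1)^d I(0;0^{n_0},1,0^{n_1-1},x_1,\dots,x_1\cdots x_{d-1},0^{n_d-1};x_1\cdots x_d).$$
The span of the polylogarithms of depth at most $d$ is denoted by $\cD_d$. Equivalently, $\cD_d$ is spanned by the correlators with at most $d+1$ nonzero entries.
\end{definition}

The space $\cD_1$ is spanned by classical polylogarithms. In weight $2k$ we add to the polylogarithms of depth less than $k$ one more function of $k-1$ arguments.

\begin{definition}
The Nielsen function of weight $2k$ is
$$N_k(x_2,\dots,x_k)=\Li_{k;1,\dots,1}(1,x_2,\dots,x_k).$$
Let $\cP_k(F)\subset\cL_{2k}(F)$ be spanned by $\cD_{k-1}\cL_{2k}(F)$ and the values of $N_k$, and put $\cQ_k(F)=\cL_{2k}(F)/\cP_k(F)$. The class of $\Li_{k;1,\dots,1}(x_1,\dots,x_k)$ in $\cQ_k(F)$ is denoted by $\{x_1,\dots,x_k\}$. We set it equal to zero if some $x_i$ is $0$ or $\infty$.
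\end{definition}

Our first result is that this function has the symmetries of the dilogarithm in each argument separately.

\begin{theorem}\label{first}
For every $k\ge2$ and every $i$, the element $\{x_1,\dots,x_k\}$ changes sign when $x_i$ is replaced by $1/x_i$ or by $1-x_i$.
\end{theorem}

Put $\crr(a,b,c,d)=\dfrac{(a-b)(c-d)}{(b-c)(d-a)}$. Let $B_2(F)$ be the space with generators $\{x\}_2$, $x\in F\setminus\{0,1\}$, and five-term relations
$$\sum_{i=0}^4(-1)^i\{\crr(w_0,\dots,\widehat{w_i},\dots,w_4)\}_2=0$$
for distinct $w_i\in\PP^1(F)$; we put $\{1\}_2=0$. It is isomorphic to $\cL_2(F)$ \cite[\S2.2]{MR}. Let $\CoLie_kV$ be the quotient of $V^{\otimes k}$ by shuffle products.

Discard the terms of $\Delta$ with a factor of weight one, and iterate the resulting map $k-1$ times. After a rescaling this gives a map $\delta_k\colon\cL_{2k}(F)\to\CoLie_kB_2(F)$ such that
\begin{equation}\label{delta}
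\delta_k(\cD_{k-1})=0,\qquad \delta_k\Li_{k;1,\dots,1}(x_1,\dots,x_k)=\{x_1\}_2\otimes\dots\otimes\{x_k\}_2,
\end{equation}
see \cite[\S4]{MR} and \cite[\S2]{C}. Our main result determines its kernel.

\begin{theorem}\label{second}
For every $k\ge2$ the function $\{x_1,\dots,x_k\}$ satisfies the five-term relation in each argument, and there is an exact sequence
$$0\longrightarrow\cP_k(F)\longrightarrow\cL_{2k}(F)\stackrel{\delta_k}{\longrightarrow}\CoLie_kB_2(F)\longrightarrow0.$$
\end{theorem}

For functions of one variable this takes the form of the main theorem of \cite{R1}. Let $A$ be the space of divisors of degree zero on $\PP^1(\C)$. The divisor map $\cL_1(\C(t))\to A$ extends uniquely to a morphism of graded Lie coalgebras with components $J_n\colon\cL_n(\C(t))\to\CoLie_nA$. Let $\mathcal{E}_{2k}$ be the space of formal linear combinations of the generators of $\cP_k(\C(t))$. These are polylogarithms with at most $k-1$ rational functions as arguments. Let $\mathcal{A}_{2k}\subset\mathcal{E}_{2k}$ be the space of functional equations, that is, of the combinations whose value lies in $\cL_{2k}(\C)$.

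\begin{theorem}\label{third}
For every $k\ge2$ there is an exact sequence
$$0\longrightarrow\mathcal{A}_{2k}\longrightarrow\mathcal{E}_{2k}\stackrel{J_{2k}}{\longrightarrow}\CoLie_{2k}A\stackrel{K_{2k}}{\longrightarrow}\frac{\CoLie_kB_2(\C(t))}{\CoLie_kB_2(\C)}\longrightarrow0,$$
where $K_{2k}$ is determined by $K_{2k}\circ J_{2k}=\delta_k$ on $\cL_{2k}(\C(t))$.
\end{theorem}

Since $\delta_k$ kills the elements in (ii) below, and (iii) is the case $x_1=1$ of (ii), theorem \ref{second} also gives the following.

\begin{corollary}\label{cor}
For every $k\ge2$ the following are equivalent:
\begin{enumerate}
\item[(i)] the kernel of $\delta_k$ is $\cD_{k-1}\cL_{2k}(F)$;
\item[(ii)] $\Li_{k;1,\dots,1}(x_1,x_2,\dots,x_k)+\Li_{k;1,\dots,1}(1/x_1,x_2,\dots,x_k)\in\cD_{k-1}$ for all $x_i\in F^\times$;
\item[(iii)] $N_k(x_2,\dots,x_k)\in\cD_{k-1}$ for all $x_i\in F^\times$.
\end{enumerate}
\end{corollary}

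\section{Examples and motivation.}

We first deduce theorem \ref{third} from theorem \ref{second}. Then we compare the results with what is known in weights four and six, and with Goncharov's conjecture. The next lemma is standard; its analogue for classical polylogarithms is the first theorem of \cite{R1}.

\begin{lemma}\label{symbol}
The map $J_n$ induces an isomorphism $\cL_n(\C(t))/\cL_n(\C)\cong\CoLie_nA$.
\end{lemma}

\begin{proof}
The map is surjective, because it sends $\Cor(p_1,\dots,p_n,t)$ to $\pm\bigotimes_i([p_i]-[\infty])$. We prove injectivity by induction, the case $n=1$ being clear.

Let $J_n\xi=0$. By induction $\Delta\xi=\alpha+\sum a_i\wedge f_i$, where $\alpha\in\bigwedge^2\cL(\C)$ and the $a_i\in\cL(\C)$ are linearly independent. By the co-Jacobi identity the images of the $f_i$ in $\CoLie A$ have zero cobracket, so they lie in $A$. After changing $\alpha$ we therefore have
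$$\Delta\xi=\alpha+\sum_{p\in\C} a_p\wedge\log(t-p),\qquad a_p\in\cL_{n-1}(\C).$$
Specialization at $p$ commutes with $\Delta$, and in weight at least two it does not depend on the uniformizer. Comparing the uniformizers $t-p$ and $c(t-p)$, we get $a_p\wedge\log c=0$ for all $c\in\C^\times$. Hence $a_p=0$. So $\xi$ minus any of its specializations has zero cobracket, and $\xi$ is constant.
\end{proof}

\begin{proof}[Proof of theorem \ref{third}]
By lemma \ref{symbol} the map $K_{2k}$ is well defined and the sequence is exact at $\mathcal{E}_{2k}$. By \eqref{delta}, $K_{2k}$ is surjective and vanishes on $J_{2k}(\mathcal{E}_{2k})$. Suppose that $K_{2k}J_{2k}\xi=0$ for some $\xi\in\cL_{2k}(\C(t))$. Then $\delta_k\xi=\delta_k\xi_0$ for some $\xi_0\in\cL_{2k}(\C)$. By theorem \ref{second} we have $\xi-\xi_0\in\cP_k(\C(t))$, and this element has the same image under $J_{2k}$ as $\xi$.
\end{proof}

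\medskip\noindent{\bf Weight four.}
The function $N_2(x)$ is a combination of $\Li_4(x)$, $\Li_4(1-x)$ and $\Li_4(1-1/x)$, by a classical formula recalled in \cite[\S1]{C}. So $\cP_2$ is spanned by values of $\Li_4$. The last term in theorem \ref{third} is an extension of $\bigwedge^2(\bigwedge^2A)$ by $\bigwedge^2A\otimes B_2(\C)$, and the kernel of $\CoLie_4A\to\bigwedge^2(\bigwedge^2A)$ is $(\mathrm{Sym}^3A\otimes A)/\mathrm{Sym}^4A$. Restricting to this kernel we recover the exact sequence of Rudenko \cite{R1}:
$$\Q[\C(t)]\longrightarrow\frac{\mathrm{Sym}^3A\otimes A}{\mathrm{Sym}^4A}\longrightarrow{\textstyle\bigwedge^2}A\otimes B_2(\C)\longrightarrow0.$$
Over a general field the case $k=2$ is due to Gangl \cite{Ga}, with a second proof by Goncharov and Rudenko \cite{GR}.

\medskip\noindent{\bf Weight six.}
Matveiakin and Rudenko \cite{MR} proved the five-term relation for $\Li_{3;1,1,1}$ modulo $\cD_2$ and modulo the two-term symmetries. Charlton \cite{C} then proved that $N_3\in\cD_2$ and established the symmetries. Together these results give the case $k=3$ of theorem \ref{second}, with $\cP_3=\cD_2\cL_6$.

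\medskip\noindent{\bf Higher weights.}
Rudenko \cite{R2} showed that every polylogarithm of weight $2k$ has depth at most $k$. Statement (i) of corollary \ref{cor} is the next case of Goncharov's depth conjecture \cite[Conjecture 7.6]{G}, called the first obstructed case in \cite{MR}. Charlton \cite{C} divides it into three conjectures of increasing generality. These are the higher Nielsen formulae (statement (iii)), the higher Zagier formulae (the two-term symmetries), and the higher Gangl formula (the five-term relation). Theorems \ref{first} and \ref{second} show that the first implies the other two for every $k$.

We do not prove the higher Nielsen formulae. Our exact sequences are unconditional, but for $k\ge4$ we do not show that the generator $N_k$ is redundant, as the depth conjecture predicts. Nor do we determine the span of the classical polylogarithms in weight five or more.

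As in \cite{GR}, \cite{MR} and \cite{C}, we degenerate the functional equation of the quadrangular polylogarithm. Passing through two-term and four-term relations follows Charlton's plan in weight six. Two things make the argument uniform in $k$. We use polygons with a long run of vertices $0,\infty,0,\infty,\dots$, which have very few nondegenerate quadrangulations. This gives a relation in the first two arguments, with the others arbitrary. A property of Lie polynomials then turns it into a relation in one argument.

\section{Proof of theorem \ref{first}.}

All identities in this section and the next are in $\cQ_k$. We regard $\{x_1,\dots,x_k\}$ as a linear function on words $[x_1]\cdots[x_k]$, with $[0]=[1]=[\infty]=0$. A correlator with an entry $\infty$ is defined to be zero.

For a polygon $(x_0,\dots,x_{2n+1})$ with vertices labelled by points of $\PP^1(F)$ and for $\epsilon=\pm1$ we define a combination $T^\epsilon$ of words of length $n$. Let $T^\epsilon(x_0,x_1)$ be the empty word, and put
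\begin{multline}\label{rec}
T^\epsilon(x_0,\dots,x_{2n+1})=\epsilon\sum_{i,j}\Bigl(T^\epsilon(x_0,\dots,x_i)\sh T^{-\epsilon}(x_i,\dots,x_j)\sh T^\epsilon(x_j,\dots,x_{2n+1})\Bigr)\\
\cdot\bigl[\crr(x_0,x_i,x_j,x_{2n+1})^\epsilon\bigr].
\end{multline}
Here $0<i<j<2n+1$, $i$ is odd, $j$ is even, $\sh$ is the shuffle product and the dot is concatenation. The last letter is zero if two of its four points coincide. Thus $T^\epsilon$ is a sum over the \emph{nondegenerate} quadrangulations of the polygon, those in which every quadrilateral has four different labels. In particular $T^\epsilon=0$ if $n\geq1$ and two adjacent labels are equal.

We use three known facts.

\begin{enumerate}
\item[(F1)] \emph{Shuffle relations.} The function $\{x_1,\dots,x_k\}$ vanishes on shuffle products of nonempty words. This is the quasi-shuffle relation of \cite{R2} taken modulo lower depth; see also \cite[\S2]{C}.

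\item[(F2)] \emph{Quadrangulation formula} (\cite[Theorem 1.2]{R2}, \cite[\S3.2]{MR}). The quadrangular polylogarithm $\QLi_{2k}(x_0,\dots,x_{2k+1})$ is by definition a sum of correlators $\pm\Cor(x_{i_0},\dots,x_{i_{2k}})$ over a certain set of sequences $i_0\le\dots\le i_{2k}$, one of which is $(1,2,\dots,2k+1)$. For independent variables $x_i$ it equals $\pm T^{+}(x_0,\dots,x_{2k+1})$ modulo $\cD_{k-1}$, where words are evaluated by $\Li_{k;1,\dots,1}$. By (F1), writing all words backwards only affects the overall sign.

\item[(F3)] \emph{Specialization} (\cite[\S2]{MR}, \cite[\S2]{CMRR}). For $s_0\in\PP^1(F)$ there is a map $\cL(F(s))\to\cL(F)$. On a correlator of weight at least two it is computed by making the entries regular and not all equal at $s_0$ by an affine map, and then evaluating. It preserves $\cD_d$. It sends $\Li_{k;1,\dots,1}(x_1,\dots,x_k)$ into $\cD_{k-1}$ if some $x_i(s_0)$ is $0$ or $\infty$, and to its value at $s_0$ otherwise. So it acts on $\cQ_k$, by evaluating the arguments of $\{x_1,\dots,x_k\}$.
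\end{enumerate}

Part (c) of the next lemma is the equation of Matveiakin and Rudenko \cite{MR} in $\cQ_k$. We include a proof because we need it for very degenerate polygons.

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] The elements $\{x_1,\dots,x_k\}$ span $\cQ_k(F)$.
\item[(b)] We have $\{1/x_1,\dots,1/x_k\}=(-1)^k\{x_1,\dots,x_k\}$.
\item[(c)] For arbitrary $x_0,\dots,x_{2k+2}\in\PP^1(F)$ and either $\epsilon$,
\begin{equation}\label{cocycle}
\sum_{i=0}^{2k+2}(-1)^i\,T^\epsilon(x_0,\dots,\widehat{x_i},\dots,x_{2k+2})=0.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that $\QLi_{2k}=\pm T^+$ for all tuples of points of $\PP^1(F)$. Start from independent variables and specialize them one at a time, say $s\to s_0$. The cross-ratio of $s$ and three distinct points takes a value in $\{0,1,\infty\}$ exactly when $s_0$ is one of these points. So $T^+$ specializes to its value.

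A correlator containing $s$ also specializes to its value, except possibly when $s_0=\infty$ or all its entries become equal. In these cases its value is zero, and its specialization has at most two different entries. One of them occurs at least $k+1$ times and can be translated to $0$. So the specialization lies in $\cD_{k-1}$ and is zero too.

Extend $\Cor$ and $T^+$ multilinearly to divisors, and let $D_1,\dots,D_{2k+1}$ have degree zero. Every sequence in (F2) other than $(1,\dots,2k+1)$ misses one of the indices $1,\dots,2k+1$. Hence, for any point $x_0$,
\begin{equation}\label{TCor}
T^+(x_0,D_1,\dots,D_{2k+1})=\pm\Cor(D_1,\dots,D_{2k+1}),
\end{equation}
with a sign depending only on $k$. Taking $D_i=[x_i]-[\infty]$ proves (a).

By \eqref{TCor}, correlators of divisors of degree zero are invariant under $PGL_2(F)$. Apply $x\mapsto1/x$ to $k$ copies of $[0]-[\infty]$ followed by $[v_0]-[\infty],\dots,[v_k]-[\infty]$, where $v_i\in F^\times$. Correlators with more than $k$ zeros vanish, so
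$$\Cor(0^k,v_0,\dots,v_k)=(-1)^k\Cor(0^k,1/v_0,\dots,1/v_k).$$
This is (b).

The sum $T^-$ is obtained from $T^+$ by replacing each letter $[x]$ by $-[1/x]$. By (b) the two agree on $(2k+2)$-gons, so in (c) we may take $\epsilon=1$. Put $d_i=[x_i]-[x_{i-1}]$. In the expansion of $T^+(x_0,d_1,\dots,d_{2k+1})$ all terms but one have two equal adjacent labels. Therefore
$$T^+(x_0,\dots,x_{2k+1})=\pm\Cor(d_1,\dots,d_{2k+1}).$$
Let $E_i=\Cor(d_1,\dots,\widehat{d_i},\dots,d_{2k+2})$ for $1\le i\le 2k+2$, and $E_0=E_{2k+3}=0$. Up to a common sign, the $i$-th term of \eqref{cocycle} is $(-1)^i(E_i+E_{i+1})$, and the sum telescopes.
\end{proof}

Let $z_0,z_1,\dots$ be alternately $\infty$ and $0$, starting with either value. Consider a polygon
$$(z_m,\dots,z_1,z_0,b_0,b_1,\dots,b_l),\qquad m+l=2k.$$
We call a quadrilateral of the form $(z_i,z_{i-1},b_p,b_q)$ a \emph{rung}. In a nondegenerate rung the labels $b_p,b_q$ differ from $0$ and $\infty$.

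\begin{lemma}\label{rungs}
If $m>k$, the polygon has no nondegenerate quadrangulation. If $m=k$, the only possible one is the \emph{ladder}, formed by the rungs $(z_i,z_{i-1},b_{i-1},b_i)$. If $m=k-1$, a nondegenerate quadrangulation consists of $k-1$ rungs and one extra quadrilateral, which determines it. The extra quadrilateral has the form $(z_i,b_i,b_{i+1},b_{i+2})$ or $(b_i,b_{i+1},b_{i+2},b_{i+3})$.
\end{lemma}

\begin{proof}
The quadrilateral containing the side $z_iz_{i-1}$ has no third vertex labelled $0$ or $\infty$, so it is a rung $(z_i,z_{i-1},b_{p_i},b_{q_i})$. This accounts for $m$ of the $k$ quadrilaterals. Rungs do not overlap, so $p_1<q_1\le p_2<\dots\le p_m<q_m$. Put $q_0=0$ and $p_{m+1}=l$. The remaining $k-m$ quadrilaterals fill the polygons $(b_{p_i},\dots,b_{q_i})$ and $(z_i,b_{q_i},\dots,b_{p_{i+1}})$. If $m=k$, all these polygons are segments. If $m=k-1$, one is a quadrilateral and the rest are segments.
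\end{proof}

From now on $z_0=\infty$ and $z_1=0$. The cross-ratios of the rungs are
\begin{equation}\label{cr}
\crr(0,\infty,a,b)=1-a/b,\qquad \crr(\infty,0,a,b)=1-b/a.
\end{equation}
Interchanging $0$ and $\infty$ acts on them by $x\mapsto x/(x-1)$, and on their inverses by $x\mapsto1-x$. By \eqref{rec}, the signs $\epsilon$ of adjacent rungs are opposite.

Let $\Gamma\cong S_3$ be the group generated by $\iota(x)=1/x$ and $\tau(x)=1-x$. Put $\sigma^*=\iota\sigma\iota$ for $\sigma\in\Gamma$, so that $\tau^*(x)=x/(x-1)$.

\begin{lemma}\label{diag}
For $\sigma\in\Gamma$ we have $\{\sigma x_1,\sigma^*x_2,\sigma x_3,\sigma^*x_4,\dots\}=\sgn(\sigma)^k\{x_1,\dots,x_k\}$.
\end{lemma}

\begin{proof}
The case $\sigma=\iota$ is lemma \ref{basic}(b), so it suffices to treat $\sigma=\tau^*$. Apply \eqref{cocycle} with $\epsilon=(-1)^{k-1}$ to
$$(z_{k+1},\dots,z_0,a_0,\dots,a_k).$$
Omitting an inner $z_i$ produces equal adjacent labels. Omitting some $a_j$ gives zero by lemma \ref{rungs}. What remains is
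$$T^\epsilon(z_k,\dots,z_0,a_0,\dots,a_k)=(-1)^k\,T^\epsilon(z_{k+1},\dots,z_1,a_0,\dots,a_k).$$
Both sides are ladders, and they differ by the interchange of $0$ and $\infty$. The letters in odd positions are the cross-ratios \eqref{cr}, and those in even positions are their inverses. By choosing the $a_i\in F^\times$ successively we can make the letters on the left arbitrary elements of $F\setminus\{0,1\}$. This proves the lemma.
\end{proof}

By (F3) it is enough to prove theorem \ref{first} when $x_1,\dots,x_k$ are independent variables, which we adjoin to $F$. For the rest of this section, functions of two arguments are considered only on algebraically independent pairs $(x,y)$. Such a pair can be written as
$$(x,y)=\Bigl(\frac p{p+q},\frac{r+s}r\Bigr),\qquad p+q+r+s=0,$$
and permuting $p,q,r,s$ again gives an algebraically independent pair. For a function $Y(x,y)$ put
$$Y^\sigma(x,y)=Y(\sigma x,\sigma^*y),\qquad 
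Z_Y(p,q,r,s)=Y\Bigl(\frac p{p+q},\frac{r+s}r\Bigr)+Y\Bigl(\frac q{p+q},\frac{r+s}r\Bigr).$$
Thus $Z_Y$ is $Y(x,y)+Y(1-x,y)$ in the new coordinates. Fix $x_3,\dots,x_k\in F\setminus\{0,1\}$ and let
$$X(x,y)=\{x,y,x_3,\dots,x_k\}.$$

\begin{lemma}\label{four}
The function $Z_X$ is symmetric in $p,q,r,s$, and $Z_{X^\sigma}=Z_X$ for all $\sigma\in\Gamma$.
\end{lemma}

\begin{proof}
Apply \eqref{cocycle} with $\epsilon=(-1)^k$ to
$$(z_k,\dots,z_0,a_0,\infty,a_1,\dots,a_k),\qquad a_0=p,\quad a_1=p+q,\quad a_2=p+q+r.$$
In every term below, the rung ending at $a_j$ has the sign $(-1)^j$. Choose $a_3,\dots,a_k$ so that $\crr(z_j,z_{j-1},a_{j-1},a_j)^{(-1)^j}=x_j$ for $j\ge3$. We drop the common factor $\prod_{j\ge3}(-1)^j$.

The vertex $\infty$ between $a_0$ and $a_1$ lies on no nondegenerate rung. So omitting some $a_j$ gives zero by lemma \ref{rungs}. Omitting an inner $z_i$ also gives zero. If $z_k$ or $z_0$ is omitted, the extra quadrilateral must contain $a_0,\infty,a_1$, and its fourth vertex is $a_2$ or the vertex preceding $a_0$. We have $\crr(a_0,\infty,a_1,a_2)=r/(q+r)$. Three terms remain.

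\smallskip
\emph{Omitting $z_k$}, with sign $+1$. The quadrilateral $(z_0,a_0,\infty,a_1)$ is degenerate, so we get the single word
$$\Bigl\{\frac r{q+r},1-\frac{a_0}{a_2},\tau x_3,\tau^*x_4,\dots\Bigr\}=(-1)^kX\Bigl(\frac q{q+r},1-\frac{a_2}{a_0}\Bigr).$$
The equality is lemma \ref{diag} for $\sigma=\tau$.

\smallskip
\emph{Omitting $z_0$}, with sign $(-1)^k$. Both quadrangulations contribute. As $\crr(0,a_0,\infty,a_1)=a_0/a_1$, we get
$$X\Bigl(\frac r{q+r},1-\frac{a_2}{a_0}\Bigr)-X\Bigl(\frac{p+q}p,1-\frac{a_2}{a_1}\Bigr).$$

\smallskip
\emph{Omitting the vertex between $a_0$ and $a_1$}, with sign $(-1)^k$. We get the ladder
$$-X\Bigl(\frac{p+q}q,1-\frac{a_2}{a_1}\Bigr).$$

Since $1-a_2/a_0=(p+s)/p$ and $1-a_2/a_1=r/(r+s)$, the vanishing of the sum says that
\begin{equation}\label{z1}
Z_Y(r,q,p,s)=Z_{Y^\iota}(p,q,r,s)
\end{equation}
for $Y=X$. By lemma \ref{diag}, each $X^\sigma$ is, up to sign, the function $X$ formed with other $x_3,\dots,x_k$. So \eqref{z1} holds for all $Y=X^\sigma$. Directly from the definition we also have
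\begin{equation}\label{z2}
Z_Y(q,p,r,s)=Z_Y(p,q,r,s),\qquad Z_Y(p,q,s,r)=Z_{Y^\tau}(p,q,r,s).
\end{equation}
The three transpositions in \eqref{z1} and \eqref{z2} generate $S_4$. So $S_4$ acts on the set of functions $\{Z_{X^\sigma}\}_{\sigma\in\Gamma}$ by permuting the variables. The kernel of this action is a normal subgroup containing a transposition, hence is all of $S_4$. Now \eqref{z1} and \eqref{z2} give $Z_Y=Z_{Y^\iota}=Z_{Y^\tau}$ for all $Y=X^\sigma$.
\end{proof}

Consider the central idempotent
$$P=1-\frac16\sum_{\sigma\in\Gamma}\sgn(\sigma)\,\sigma\in\Q[\Gamma].$$
In any representation, its kernel is the subspace on which $\Gamma$ acts by the sign character. Let $P_1$ and $P_2$ denote its action on the first and the second argument of a function. They commute with $Y\mapsto Y^\sigma$.

\begin{lemma}\label{sym}
The function $U=P_1X$ satisfies $U(x,y)=U(y,x)$.
\end{lemma}

\begin{proof}
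We have $Z_{P_1Y}=Z_Y$ for every $Y$. Moreover,
\begin{equation}\label{crit}
\text{if } Z_{Y^\sigma}=0 \text{ for all }\sigma\in\Gamma,\text{ then } P_1Y=0,
\end{equation}
because in that case all three involutions of $\Gamma$, acting on the first argument, change the sign of $Y$. By lemma \ref{four} we may apply \eqref{crit} to $X-X^\sigma$. This gives $U^\sigma=U$ for all $\sigma$. It follows that $P_2U=P_1U=U$. Hence $V(x,y)=U(y,x)$ also satisfies $V^\sigma=V$ and $P_1V=V$.

Using first $U^\iota=U$, and then $U^\tau=U$ in the second summand, we get
\begin{align*}
Z_V(p,q,r,s)&=U\Bigl(\frac r{r+s},\frac{p+q}p\Bigr)+U\Bigl(\frac r{r+s},\frac{p+q}q\Bigr)\\
&=U\Bigl(\frac r{r+s},\frac{p+q}p\Bigr)+U\Bigl(\frac s{r+s},\frac{p+q}p\Bigr)=Z_U(r,s,p,q).
\end{align*}
The function $Z_U=Z_X$ is symmetric, so $Z_{U-V}=0$. As $(U-V)^\sigma=U-V$, statement \eqref{crit} gives $U-V=P_1(U-V)=0$.
\end{proof}

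\begin{proof}[Proof of theorem \ref{first}]
Let $x_1,\dots,x_k$ be independent variables. Fix a nonempty set $S\subset\{1,\dots,k\}$. Put $w_i=P[x_i]$ for $i\in S$, and $w_i=(1-P)[x_i]$ for $i\notin S$. For $\pi\in S_k$ let $c_\pi=\{w_{\pi(1)},\dots,w_{\pi(k)}\}$. We claim that all $c_\pi$ vanish.

By lemma \ref{sym} we have $\{Pw_i,w_j,\dots\}=\{Pw_j,w_i,\dots\}$ for $i\ne j$. So $c_\pi=0$ if $\pi(1)\in S$ and $\pi(2)\notin S$. If $\pi(1)$ and $\pi(2)$ both lie in $S$, then $c_\pi$ does not change when they are interchanged.

Consider the polynomial in noncommuting variables
$$\omega=\sum_{\pi\in S_k}c_\pi\,e_{\pi(1)}\cdots e_{\pi(k)},$$
with coefficients in $\cQ_k$. By (F1) and Ree's theorem \cite[Chapter 3]{Re}, it is a Lie polynomial. For fixed $i$, the brackets
$$e_\pi=[\dots[[e_{\pi(1)},e_{\pi(2)}],e_{\pi(3)}],\dots,e_{\pi(k)}],\qquad \pi(1)=i,$$
form a basis of the multilinear Lie polynomials. The only word of $e_\pi$ beginning with $e_i$ is $e_{\pi(1)}\cdots e_{\pi(k)}$. Therefore $\omega=\sum_{\pi(1)=i}c_\pi e_\pi$. Summing over $i\in S$, we get
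$$|S|\,\omega=\sum_{\pi(1)\in S}c_\pi e_\pi=\sum_{\pi(1),\pi(2)\in S}c_\pi e_\pi=0,$$
since in the last sum $c_\pi$ is symmetric and $e_\pi$ is antisymmetric in $\pi(1),\pi(2)$. This proves the claim.

Expanding $[x_i]=P[x_i]+(1-P)[x_i]$, we now find that
$$\{x_1,\dots,x_k\}=\{(1-P)[x_1],\dots,(1-P)[x_k]\}.$$
The right side transforms by the sign character of $\Gamma$ in each variable.
\end{proof}

\section{Proof of theorem \ref{second}.}

By theorem \ref{first} we may take letters modulo the relations $[\sigma x]=\sgn(\sigma)[x]$. The letter $\langle a,b,c,d\rangle=[\crr(a,b,c,d)]$ is then alternating in its four points. Also $\epsilon[x^\epsilon]=[x]$, so the signs $\epsilon$ disappear from \eqref{rec}. The five-term element
$$R(w_0,\dots,w_4)=\sum_{i=0}^4(-1)^i\langle w_0,\dots,\widehat{w_i},\dots,w_4\rangle$$
is alternating and projectively invariant.

\begin{lemma}\label{five}
We have $\{R(w_0,\dots,w_4),x_2,\dots,x_k\}=0$ for all distinct $w_i\in\PP^1(F)$ and all $x_j\in F\setminus\{0,1\}$.
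\end{lemma}

\begin{proof}
Apply \eqref{cocycle} to
$$(z_k,\dots,z_0,a_0,\dots,a_{k+1}),\qquad a_j\in F^\times.$$
Put $y_{p,q}=\langle z_1,z_0,a_p,a_q\rangle$. The rung $(z_i,z_{i-1},a_p,a_q)$ gives the letter $(-1)^{i-1}y_{p,q}$. Let $\kappa=\prod_{i=1}^{k-1}(-1)^{i-1}$. Combining the signs of the rungs with those in \eqref{cocycle}, we get the factor $\kappa$ when $z_k$ is omitted, $-\kappa$ when $z_0$ is omitted, and $(-1)^j\kappa$ when $a_j$ is omitted. The other omissions give zero.

Now use lemma \ref{rungs}. The quadrangulations with extra quadrilateral $(a_i,\dots,a_{i+3})$ give the same words whether $z_k$ or $z_0$ is omitted, so they cancel. Let $L_j$ be the word formed by the letters $y_{p,q}$, where $p,q$ run through consecutive members of $0,\dots,\widehat{j},\dots,k+1$. Put
$$h_i=\langle z_i,a_i,a_{i+1},a_{i+2}\rangle-\langle z_{i+1},a_i,a_{i+1},a_{i+2}\rangle.$$
The relation becomes
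$$\sum_{j=0}^{k+1}(-1)^j\{L_j\}+\sum_{i=0}^{k-1}\{y_{0,1},\dots,y_{i-1,i},\,h_i,\,y_{i+2,i+3},\dots,y_{k,k+1}\}=0.$$
The terms with $j\ge2$ or $i\ge1$ begin with $y_{0,1}$, and their other letters do not involve $a_0$. The three remaining terms end with $y_{2,3},\dots,y_{k,k+1}$, and their first letters add up to
$$h_0+y_{1,2}-y_{0,2}=R(z_1,z_0,a_0,a_1,a_2)-y_{0,1}.$$

Let $x,y\in F\setminus\{0,1\}$, and take $a_0=x$, $a_1=1$, $a_2=y$. Choose $a_3,\dots,a_{k+1}$, independently of $x$, so that $y_{j,j+1}=[x_j]$ for $j\ge2$. We have shown that
$$\Phi(x,y)=\{R(0,\infty,x,1,y),x_2,\dots,x_k\}$$
is a combination of words in which $x$ occurs only through the first letter $y_{0,1}=[1-x]=-[x]$. Hence $\Phi(1/x,y)=-\Phi(x,y)$. Since $R$ is alternating, $\Phi(y,x)=-\Phi(x,y)$, so inverting $y$ changes the sign as well. Therefore
$$\Phi(1/x,1/y)=\Phi(x,y).$$
On the other hand,
$$R(0,\infty,1/x,1,1/y)=R(\infty,0,x,1,y)=-R(0,\infty,x,1,y),$$
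so $\Phi(1/x,1/y)=-\Phi(x,y)$. Thus $\Phi=0$. Any five distinct points are projectively equivalent to some $(0,\infty,x,1,y)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of theorem \ref{second}]
Let $u,v$ be words and $w$ a letter. Modulo shuffle products, $uwv=\pm w(\tilde u\sh v)$, where $\tilde u$ is $u$ written backwards. So by (F1) and lemma \ref{five} the five-term relation holds in every argument. Using (F1) once more, we get a well-defined map
$$\CoLie_kB_2(F)\longrightarrow\cQ_k(F),\qquad \{x_1\}_2\otimes\dots\otimes\{x_k\}_2\longmapsto\{x_1,\dots,x_k\}.$$
It is surjective by lemma \ref{basic}(a). By \eqref{delta}, $\delta_k$ vanishes on $\cP_k(F)$ and induces a left inverse of this map. Hence $\delta_k\colon\cQ_k(F)\to\CoLie_kB_2(F)$ is an isomorphism.
\end{proof}

\end{document}
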